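\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Bb}{\mathbf B}
\newcommand{\one}{\mathbf 1}

\title{Minimum energy and nucleation in infinite volume:\\
from the metastable to the stable phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
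\maketitle

\begin{abstract}
We consider the stochastic Landau-Ginzburg equation with unequal wells on the whole of $\R^d$, started in the metastable phase. Physics predicts that, for weak noise, droplets of the stable phase appear as a Poisson process and then grow at constant speed (the Kolmogorov-Johnson-Mehl-Avrami law), and that their rate is given by Langer's formula. Rigorous results on this kind of relaxation in infinite volume concern spin systems and give only the exponential order of the relaxation time. Our first main result (Theorem \ref{th:KJMA}) is the full limit law, for spatially correlated noise in every dimension and for white noise in dimension one. The exponent of the relaxation time is the value of a minimum energy problem with infinite horizon, divided by $d+1$. The proof compares the equation with auxiliary problems on bounded cubes and uses neither reversibility nor any information on critical droplets. For white noise on the line we also prove Langer's formula (Theorem \ref{th:Langer}), which makes the time scale explicit up to a factor $1+o(1)$.
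\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the decay of a metastable phase which fills the whole space. The model is the Landau-Ginzburg equation with small additive noise,
\begin{equation}\label{eq:SPDE}
\partial_tY=\Delta Y+Y(1-Y)(Y-a)+\sqrt\eps\,B\dot W\quad\text{on }]0,\infty[\,\times\R^d,\qquad Y(0)=0,
\end{equation}
with $0<a<1/2$. The state $0$ is metastable and the state $1$ is stable.

The physical theory of the decay has two parts. Langer \cite{Langer} computed formally the rate $\Lambda$, per unit time and volume, at which supercritical droplets appear; see \cite{BL} for one-dimensional fields. Kolmogorov \cite{Kol}, Johnson and Mehl \cite{JM} and Avrami \cite{Avr} postulated that droplets appear as a Poisson process and grow at a constant speed. The relaxation time is then of order $\Lambda^{-1/(d+1)}$, and its law is Weibull rather than exponential. Our goal is to derive both parts from \eqref{eq:SPDE}.

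On a fixed bounded domain a single droplet decides the transition. Its exponential order was found in \cite{FJL}, and sharp asymptotics for gradient systems in \cite{BG,Barret,BDW,BrDG}. In infinite volume nucleation competes with growth. For the kinetic Ising model the exponential order of the relaxation time was obtained by Dehghanpour and Schonmann \cite{DS}, Schonmann and Shlosman \cite{SS} and Cerf and Manzo \cite{CM}. These are the results closest to ours. Finer estimates are known for the appearance of the first droplet in a large box \cite{BHS}, and for growth models in which the nucleation rate is a parameter \cite{BGMRS}. The closing chapters of \cite{BH} discuss what remains open. To our knowledge, neither the limit law nor the prefactor of the infinite volume relaxation time was known, for the Ising model or for \eqref{eq:SPDE}.

Theorem \ref{th:KJMA} gives the limit law and the exponent in every dimension. Theorem \ref{th:Langer} gives the prefactor for $d=1$ and white noise. For $d\ge2$ we assume that the noise is smooth in space, and we do not compute the prefactor.

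Our minimum energy problem is analogous to the one which Acquistapace and Gozzi \cite{AG} study for linear systems. They measure a fluctuation by the minimum energy of a control which produces it from the stationary state at time $-\infty$, and they reach this value through auxiliary finite horizon problems and a comparison lemma. They do not consider nucleation. Here the energy plays three roles. Its minimum gives the exponent. A bound on it limits the number of places where the noise is large, so that fronts keep their deterministic speed for exponentially long times. Finally, controls of vanishing energy decide the fate of almost critical droplets, and this allows a comparison with problems on bounded cubes.

\subsection{Plan of the paper}

Section 2 introduces the equation and the minimum energy problem, and states the theorems. Section 3 deals with the auxiliary problem; its central point is the comparison Lemma \ref{lem:key}. Theorem \ref{th:KJMA} is proved in Section 4 and Theorem \ref{th:Langer} in Section 5. The Appendix contains barriers for fronts and a computation with the Gibbs measure on a long circle.

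\section{The problem and the main results}

\subsection{The state equation}

\begin{Notation}
Points of $\R^{1+d}$ are written $P=(t,x)$, and distances between them are taken in the maximum norm. We set $Q(P,\varrho)=P+\,]-\varrho,\varrho[^{1+d}$. The closed Euclidean balls of $\R^d$ are $\Bb(x,\varrho)$, and $v_d$ is the volume of the unit ball. Constants $c,C>0$ do not depend on $\eps$, which is always supposed small enough.
\end{Notation}

The following assumption holds throughout.

\begin{Hypothesis}\label{hp}
\begin{itemize}
\item[]
\item[(i)] $f(y)=y(1-y)(y-a)$ with $0<a<1/2$;
\item[(ii)] $Bu=\sqrt2\,k*u$ (convolution in $x$), where $k\in C_c^\infty(\R^d)$ and $\int k=1$; if $d=1$ we also allow $B=\sqrt2\,I$;
\item[(iii)] $\dot W$ is a white noise on $\R^{1+d}$.
\end{itemize}
\end{Hypothesis}

The speed of planar fronts is $c_*=(1-2a)/\sqrt2<1$. Note that $f'\le1$. We fix $\theta>0$ such that
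\begin{equation}\label{eq:theta}
f'\le-a/2\quad\text{on }\ ]-\infty,8\theta]\cup[1-8\theta,\infty[\,.
\end{equation}
Let $A=\Delta-a$. For $u\in L^2(\R^{1+d})$ set
$$\Lc u(t)=\int_{-\infty}^te^{(t-s)A}Bu(s)\,ds,\qquad J(u)=\frac12\|u\|_{L^2}^2.$$
The operator $\Lc$ is a convolution, and the $L^2$ norms of its kernel on the unit cubes are summable. Hence $\Lc u$ is continuous and, by Young's inequality,
\begin{equation}\label{eq:amalgam}
\sum_{n\in\Z^{1+d}}\ \sup_{n+[0,1]^{1+d}}|\Lc u|^2\le C_0^2\,\|u\|_{L^2}^2.
\end{equation}
The Gaussian fields $Z=\Lc\dot W$ and $Z^+=\Lc(\one_{t>0}\dot W)$ are continuous, and $Z$ is stationary.

\begin{Definition}
Let $z$ be continuous and $\sigma\in\R$. A continuous function $y$ solves $E(z,\sigma)$ in an open set if, in the sense of distributions,
$$(\partial_t-\Delta)(y-z)=f(y)+az+\sigma .$$
Subsolutions and supersolutions are defined by the corresponding inequalities. Solutions of $E(0,0)$ are called free.
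\end{Definition}

We will use the following standard facts.

\begin{Proposition}\label{pr:basic}
\begin{itemize}
\item[]
\item[(i)] In an open set, $E(z,\sigma)$ depends only on the restriction of $(\partial_t-A)z+\sigma$ to that set.
\item[(ii)] In a box the comparison principle holds, and continuous data on the parabolic boundary determine a unique solution.
\item[(iii)] If $|\sigma|\le1$, a solution in $Q(P,1)$ satisfies $|y(P)|\le C_1(1+\sup_{Q(P,1)}|z|)$.
\item[(iv)] Let $y_j$ solve $E(z_j,\sigma_j)$ in cubes exhausting $\R^{1+d}$, with $z_j\to z$ locally uniformly and $\sigma_j\to0$. Then a subsequence converges locally uniformly to a solution of $E(z,0)$.
\item[(v)] A free solution $w$ on $\R^{1+d}$ takes values in $[0,1]$. If $w\le2\theta$ then $w\equiv0$, and if $w\ge1-\theta$ then $w\equiv1$.
\end{itemize}
\end{Proposition}

\begin{proof}
Part (i) is clear, and (ii) is classical since $f'\le1$. For (iii), with $P=0$, compare $\pm(y-z)$ with $C[1+\sup|z|+(1+t)^{-1/2}+(1-|x|^2)^{-1}]$, using the cubic decay of $f$. Part (iv) follows from (iii) and interior estimates for $y_j-z_j$. Part (v) follows from (iii) and comparison with $y'=f(y)$.
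\end{proof}

The solution $Y_\eps$ of \eqref{eq:SPDE} is the solution of $E(\sqrt\eps Z^+,0)$ on $\R^{1+d}$ which vanishes for $t\le0$. It exists by (ii) and (iv). It is unique because $f'\le1$ and, by (iii), solutions grow at most polynomially.

\subsection{The minimum energy problem with infinite horizon}

Given $u\in L^2(\R^{1+d})$, consider
$$\partial_ty=\Delta y+f(y)+Bu,\qquad \lim_{t\to-\infty}\|y(t)\|_\infty=0 .$$
This is the equation $E(\Lc u,0)$. Since $\Lc u$ vanishes at infinity, a contraction argument near $t=-\infty$ gives a unique solution $y_u$. The minimum energy of nucleation is
\begin{equation}\label{eq:V}
\bar V=\inf\{J(u):\ u=0\text{ for }t>0,\ \ y_u(t)\to1\text{ locally uniformly as }t\to+\infty\}.
\end{equation}
In the language of \cite{AG}, this is the infimum of the value function $V_\infty$ over the states attracted by $1$.

We have $\bar V>0$, because $\Lc u+\theta$ is a supersolution when $J(u)$ is small. We check that $\bar V<\infty$ at the end of Appendix \ref{app:fronts}. The next lemma translates energy into probability.

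\begin{Lemma}\label{lem:gauss}
Let $z=\sqrt\eps Z$, and let $Q$ be a cube whose side is bounded by a fixed power of $\log(1/\eps)$.
\begin{itemize}
\item[(i)] $\Pb(\sup_Q|z|\le\eps^{1/3})\to1$.
\item[(ii)] Let $v>0$. With probability at least $1-e^{-v/\eps}$ there is $u$ with $J(u)\le v$ and $\sup_Q|z-\Lc u|\le\eps^{1/3}$.
\item[(iii)] $\Pb(\sup_Q|z-\Lc u|\le\eps^{1/3})\ge\frac12e^{-J(u)/\eps}$ for every $u$.
\item[(iv)] If $\|u\|_{L^2}\le\eps^{15/8}$, then for every measurable set $\Gamma$ of fields
$$\Pb(z+\Lc u\in\Gamma)\le(1+\sqrt\eps)\,\Pb(z\in\Gamma)+\exp(-\eps^{-4/3}).$$
\end{itemize}
Parts (i) and (ii) also hold for $z=\sqrt\eps Z^+$, uniformly in the position of $Q$.
\end{Lemma}

\begin{proof}
The expected supremum of $|Z|$ on a unit cube is finite. By Jensen's inequality it bounds that of $|Z^+|$. This gives (i). Part (ii) is Borell's isoperimetric inequality \cite{Borell} applied to the set in (i). Part (iii) follows from the Cameron-Martin formula and the symmetry of that set.

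In (iv) the Cameron-Martin density is $e^{hN-h^2/2}$, where $N$ is standard normal and $h\le\eps^{11/8}$. Split the expectation according to whether $N\le\eps^{-3/4}$.
\end{proof}

\subsection{The method and the main results}

We use the scales
$$r=\lceil\log(1/\eps)\rceil,\qquad R=r^2,\qquad T=r^{3d+7},$$
and the constant $K=1+C_1(2+C_0\sqrt{2\bar V+2})$.

\begin{Definition}
A function $y$ has a \emph{droplet} at $(t,x)$ if $y\ge1-\theta$ on $\{t\}\times\Bb(x,r)$.

For $n\in\Z^{1+d}$, the \emph{auxiliary problem} is $E(z,\sigma)$ in $Q_n=Q(n,r^3)$, with the value $-K$ on the parabolic boundary. Its solution is denoted by $y_n^\sigma$. The site $n$ is \emph{$\sigma$-fertile} if $y_n^\sigma$ has a droplet contained in $Q_n$.
\end{Definition}

Taking $z=\sqrt\eps Z$, we define the nucleation rate and the associated scale by
$$\Lambda_\eps=T^{-(d+1)}\,\Pb\big(\text{some }n\in[0,T[^{1+d}\text{ is $0$-fertile}\big),\qquad \ell_\eps=\Lambda_\eps^{-1/(d+1)}.$$
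Let $\mathcal P$ be a Poisson process of unit intensity on $]0,\infty[\,\times\R^d$, and set
$$\mathcal C=\bigcup_{(s,x')\in\mathcal P}\{(t,x):\ |x-x'|<c_*(t-s)\}.$$

\begin{Theorem}\label{th:KJMA}
Assume Hypothesis \ref{hp} and let $\eps\to0$.
\begin{itemize}
\item[(i)] $\eps\log\Lambda_\eps\to-\bar V$, and so $\eps\log\ell_\eps\to\bar V/(d+1)$.
\item[(ii)] The finite dimensional distributions of $Y_\eps(\ell_\eps t,\ell_\eps x)$, $t>0$, $x\in\R^d$, converge to those of $\one_{\mathcal C}(t,x)$.
\item[(iii)] Let $\tau_\eps$ be the first time at which $Y_\eps$ has a droplet centred at $x=0$. For every $t>0$,
$$\lim\Pb\big(Y_\eps(\ell_\eps t,0)<\tfrac12\big)=\lim\Pb(\tau_\eps>\ell_\eps t)=\exp\Big(-\frac{v_d\,c_*^d\,t^{d+1}}{d+1}\Big).$$
\end{itemize}
\end{Theorem}

For $d=1$ the even, positive, decaying solution of $q''+f(q)=0$ is
$$q(x)=\frac{3a}{1+a+\beta\cosh(\sqrt a\,x)},\qquad\beta=\sqrt{(1-2a)(1-a/2)} .$$
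Set $\Ec_*=\int_\R (q')^2$. The operator $H=-\partial_x^2-f'(q)$ annihilates $q'$, which has exactly one zero. Hence $H$ has exactly one negative eigenvalue, which we call $-\lambda$.

\begin{Theorem}\label{th:Langer}
Let $d=1$ and $B=\sqrt2\,I$. Then $\bar V=\Ec_*$ and
\begin{equation}\label{eq:Langer}
\Lambda_\eps\sim\frac{3\lambda\,a^{7/4}}{\pi^{3/2}\beta}\ \eps^{-1/2}\,e^{-\Ec_*/\eps}.
\end{equation}
\end{Theorem}

The right hand side is Langer's expression, with the ratio of determinants evaluated (see \eqref{eq:mass} and \eqref{eq:det}).

The main difficulty is that a region of size $\ell_\eps$ contains exponentially many large fluctuations which fail to nucleate. We must show that they neither survive nor cooperate. The argument has three parts.
\begin{itemize}
\item A solution which neither dies out nor spreads is exponentially sensitive to the forcing $\sigma$. So an extra forcing $\eps^2$ turns it into a droplet.
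\item It follows that every lasting departure from the phase $0$ can be traced back to a $2\eps^2$-fertile site, at speed at most $c_*+o(1)$. Conversely, every $0$-fertile site emits a front of speed at least $c_*-o(1)$.
\item The extra forcing has so little energy that the two kinds of fertile sites coincide with high probability.
\end{itemize}
The last point resembles sprinkling in percolation, and the backward tracing resembles the use of space-time clusters in \cite{DS,CM}. Sharp thresholds for deterministic bistable equations are due to \cite{Zlatos,DM,Pol}. The idea of deducing instability from the derivatives of the solution appears in \cite{Pol}; see \cite{LWWW} for a Liouville theorem on stable steady states. We need a version for time dependent solutions without decay in space.

\section{The auxiliary problem}

In this section $\eta\in\,]0,c_*/3[$ is fixed, and constants may depend on it. The first lemma is proved in Appendix \ref{app:fronts}. It involves a radius $\rho$, and we say that $y$ has a \emph{seed} at $(t,x)$ if $y\ge1-\theta$ on $\{t\}\times\Bb(x,\rho)$.

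\begin{Lemma}\label{lem:front}
There are $\rho,\tau,\delta,L>0$ with the following property. Let $y$ solve $E(z,\sigma)$ in $Q(P,L)$, with $|z|,|\sigma|\le\delta$ there. Then:
\begin{itemize}
\item[(i)] $y(P)>-\theta$;
\item[(ii)] if $y$ has a seed at $P$, it has one at $P+(s,x)$ whenever $\tau\le s\le2\tau$ and $|x|\le(c_*-\eta)s$;
\item[(iii)] if $y(P)\ge2\theta$, then $y(P-(\tau,x))\ge2\theta$ for some $|x|\le(c_*+\eta)\tau$.
\end{itemize}
\end{Lemma}

\subsection{Instability of undecided solutions}

Let $\mathcal W$ be the set of free solutions $w$ on $\R^{1+d}$ such that $\min_{\Bb(x,\rho)}w(t,\cdot)\le1-\theta$ for all $(t,x)$. This set is translation invariant, bounded in $C^2$ and compact in $C^1_{loc}$. Let $X$ be the Brownian motion with generator $\Delta$, started at $0$. For $w\in\mathcal W$ the formula
$$\Phi_sh(t,x)=\Eb\Big[\exp\Big(\int_0^sf'(w(t-s',x+X_{s'}))\,ds'\Big)\,h(t-s,x+X_s)\Big]$$
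defines a positive semigroup on the bounded Borel functions on $\R^{1+d}$.

\begin{Lemma}\label{lem:liouville}
If $w\in\mathcal W$ and $w(0,0)\ge\theta$, then $I(s)=\Phi_s\one_{\{w>\theta\}}(0,0)$ is unbounded on $]0,\infty[$.
\end{Lemma}

\begin{proof}
Let $Dw$ be the space-time gradient and $\gamma=|Dw|$. The components of $Dw$ are bounded solutions of the linearized equation, so $\Phi_sDw=Dw$. Hence $\Phi_s\gamma\ge\gamma$, and $G(s)=\Phi_s\gamma(0,0)$ is nondecreasing. Set $N(s)=\Phi_s1(0,0)$, so that $G\le CN$.

{\bf Step 1.} We show that if $G$ is constant, then $N$ grows exponentially. In this case there is equality in $|\Phi_sDw|\le\Phi_s|Dw|$ at the origin for all $s$. So, for $t<0$, $Dw$ is everywhere a nonnegative multiple of $(\kappa_0,\kappa)=Dw(0,0)$. By the linearized equation the same holds for $t\ge0$.

If this vector vanishes, $w$ is constant, and then $w\equiv a$. Otherwise $w=\varphi(\kappa_0t+\kappa\cdot x)$, where $\varphi$ is nondecreasing and nonconstant, and
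$$\kappa_0\varphi'=|\kappa|^2\varphi''+f(\varphi).$$
The limits $\varphi(\pm\infty)$ are zeros of $f$, and $\varphi(+\infty)\neq1$ because $w\in\mathcal W$. So $\varphi$ goes from $0$ to $a$. Multiplying by $\varphi'$ gives $\kappa_0\int(\varphi')^2=\int_0^af<0$, whence $\kappa_0<0$.

In both cases $w(t,\cdot)\to a$ locally uniformly as $t\to-\infty$. Now restrict the expectation defining $N$ to paths which stay in a ball whose first Dirichlet eigenvalue is less than $f'(a)/2$. This gives exponential growth.

{\bf Step 2.} Consider the quantities
$$n\,[G(n)-G(0)]+\sum_{m=1}^nm^{-2}N(m).$$
They depend continuously on $w$ in the compact set $\{w\in\mathcal W:w(0,0)\ge\theta\}$. By Step 1 they increase to $+\infty$ with $n$. Hence, for some $n$, they exceed $1+8/a$ on the whole set. By translation invariance,
\begin{equation}\label{eq:dini}
(1+8/a)\,\one_{\{w>\theta\}}\le n(\Phi_n\gamma-\gamma)+\sum_{m=1}^nm^{-2}\Phi_m1\qquad\text{on }\R^{1+d}.
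\end{equation}

{\bf Step 3.} Suppose that $I$ is bounded. By \eqref{eq:theta},
$$N'(s)=\Phi_s(f'(w))(0,0)\le-\frac a2N(s)+2I(s).$$
Thus $N$ and $G$ are bounded, and $\int_0^SN\le\frac2a+\frac4a\int_0^SI$. Apply $\Phi_s$ to \eqref{eq:dini}, evaluate at the origin and integrate over $[0,S]$. We get
$$\Big(1+\frac8a\Big)\int_0^SI\le n^2\sup G+2n\sup N+2\int_0^SN\le C+\frac8a\int_0^SI .$$
So $I$, $N$ and $G$ are integrable on $]0,\infty[$. Being nondecreasing, $G$ vanishes. By Step 1, $N$ is then unbounded, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:double}
After decreasing $\delta$ and increasing $L$, the following holds as well. Let $y$ be as in Lemma \ref{lem:front}, with $y(P)\ge\theta$ and no seed contained in $Q(P,L)$. Let $\psi>0$ be continuous, with $(\partial_t-\Delta-f'(y))\psi\ge0$ in $Q(P,L)$. Then some $P'\in Q(P,L)$ satisfies $y(P')\ge\theta$ and $\psi(P')\le\frac12\psi(P)$.
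\end{Lemma}

\begin{proof}
Otherwise there are counterexamples $y_j,\psi_j$ with $P=0$, $\delta_j\to0$, $L_j\to\infty$ and $\psi_j(0)=1$. They satisfy $\psi_j>1/2$ on $\{y_j\ge\theta\}$. A subsequence of $y_j$ converges to some $w\in\mathcal W$ with $w(0,0)\ge\theta$. The Feynman-Kac inequality for $\psi_j$ and Fatou's lemma give $1\ge\frac12I(s)$ for all $s>0$. This contradicts Lemma \ref{lem:liouville}.
\end{proof}

\begin{Definition}
A \emph{defect} is a point where $|z|>\delta$. A point $P$ is \emph{clear} if $Q(P,R)$ contains no defect. The field $z$ is \emph{regular} at $P$ if there is $u$ with $J(u)\le\bar V+1$ and $\sup_{Q(P,T)}|z-\Lc u|\le\eps^{1/3}$.
\end{Definition}

Let $z$ be regular at $P$. By \eqref{eq:amalgam}, the defects in $Q(P,T)$ are covered by $M$ unit cubes, where \emph{$M$ does not depend on $\eps$}. By Proposition \ref{pr:basic}-(iii), solutions with $|\sigma|\le1$ satisfy $|y|\le K-1$ in $Q(P,T-1)$, at distance at least $1$ from the boundary of their domain.

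Iterating Lemma \ref{lem:front}-(ii), we see that a seed is carried along any segment which has duration at least $\tau$ and speed at most $c_*-\eta$, and stays at distance at least $L$ from the defects and from the boundary.

\begin{Lemma}\label{lem:threshold}
Let $y^\sigma$ be the solutions of $E(z,\sigma)$ in a cube, or on a time interval times a torus, with data independent of $\sigma$. Let $P$ be clear, with $Q(P,R)$ inside the domain, and let $\sigma_0\in\{0,\eps^2\}$. If $y^{\sigma_0}(P)\ge\theta$, then $y^{\sigma_0+\eps^2}$ has a droplet in $Q(P,R)$.
\end{Lemma}

\begin{proof}
A seed in $Q(P,R/2)$ produces a droplet after a time $r/(c_*-\eta)=o(R)$. So suppose that $y^{\sigma_0+\eps^2}$ has no such seed. By comparison, every $y^\sigma$ with $\sigma_0\le\sigma\le\sigma_0+\eps^2$ has no such seed and satisfies $y^\sigma(P)\ge\theta$.

The derivative $\psi=\partial_\sigma y^\sigma$ solves $(\partial_t-\Delta-f'(y^\sigma))\psi=1$ with zero data. It is therefore positive. As $y^\sigma$ is bounded in $Q(P,R-1)$, we have $\psi\ge c$ in $Q(P,R/2)$. Applying Lemma \ref{lem:double} $\lfloor R/2L\rfloor$ times gives $\psi(P)\ge c\,2^{R/2L}$. Integrating in $\sigma$, we obtain $C\ge\eps^2\,2^{r^2/2L}$. This is false for small $\eps$.
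\end{proof}

\subsection{A key comparison result}

We first show that defects cannot stop a droplet.

\begin{Lemma}\label{lem:spread}
Let $P'=P+(s,x)$ be clear, with $s\ge R$ and $|x|\le(c_*-2\eta)s$. Let $z$ be regular on the segment $[P,P']$, and let $y$ solve $E(z,0)$ within distance $R$ of it. If $y$ has a droplet at $P$, it has one at $P'$.
\end{Lemma}

\begin{proof}
Every piece of the segment of duration $(3M+1)R$ contains a clear point. Subdividing, we may assume $s\le T/2$.

Consider the segments parallel to $[P,P']$, of duration $s-R/2$, which start in $P+\{0\}\times\Bb(0,r-\rho)$. Each starts at a seed. The starting points of those which pass within distance $L$ of a defect are covered by $M$ sets of bounded diameter. Since $r\to\infty$, one of the segments carries its seed to the end.

From that endpoint, every point of $P'+\{0\}\times\Bb(0,r)$ is reached at speed at most $c_*-2\eta+4r/R\le c_*-\eta$. The segments used lie in $Q(P',R-L)$, so they carry the seed too.
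\end{proof}

In the other direction, we compare an arbitrary solution with the auxiliary one. The latter lies below it when $\sigma=0$, but the forcing $\eps^2$ turns it into an upper barrier.

\begin{Lemma}\label{lem:key}
Let $z$ be regular at the clear point $P=(t,x)$. Let $y$ solve $E(z,0)$ in $Q(P,r^3)$, with $y(P)\ge2\theta$. Suppose that some site $n$ within distance $1$ of $P$ is not $2\eps^2$-fertile. Then there is a clear point $P'=(t',x')$ with
$$y(P')\ge2\theta,\qquad R\le t-t'\le CR,\qquad|x-x'|\le CR.$$
\end{Lemma}

\begin{proof}
Let $\bar y=y_n^{\eps^2}$. By Lemma \ref{lem:threshold} and Lemma \ref{lem:front}-(i), $|\bar y|<\theta$ at all clear points of $Q(P,r^3/2)$.

Set $m=4M+2$ and $\Omega=x+[-3mR,3mR]^d$. We choose $t'\in[t-mR,t-R]$ so that all points of $[t',t'+R]\times\Omega$ are clear. This is possible because each unit cube of defects rules out an interval of length at most $3R+1$.

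Suppose that $y(t',\cdot)<2\theta$ on $\Omega$. On $[t',t]\times\Omega$ define
$$h_1(s)=4\theta\big(e^{-a(s-t')/2}-e^{-aR/2}\big)_+,\qquad
h_2(s,\zeta)=2Ke^{2(s-t')}\sum_{i=1}^d\frac{\cosh(\zeta_i-x_i)}{\cosh(3mR)} .$$
Where $h_1>0$ we have $\bar y+h_1\le5\theta$. So \eqref{eq:theta} and $f'\le1$ give
$$f(\bar y+h_1+h_2)-f(\bar y)\le-\frac a2h_1+h_2\le(\partial_s-\Delta)(h_1+h_2)+2a\theta e^{-aR/2}.$$
The last term is less than $\eps^2$. Hence $\bar y+h_1+h_2$ is a supersolution of $E(z,0)$.

This supersolution is at least $2\theta$ at time $t'$, and at least $K$ on the lateral boundary. It therefore dominates $y$. At $P$ we have $\bar y<\theta$, $h_1=0$ and $h_2\le4dKe^{-mR}<\theta$. Thus $y(P)<2\theta$, a contradiction.
\end{proof}

\subsection{Connection with the infinite horizon problem}

Let $p_\eps(\sigma)$ be the probability that a given site is $\sigma$-fertile for $z=\sqrt\eps Z$, and set $p_\eps=p_\eps(0)$. The corresponding events increase with $\sigma$.

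\begin{Proposition}\label{pr:prob}
We have $\eps\log p_\eps\to-\bar V$ and $p_\eps(2\eps^2)\le(1+2\sqrt\eps)\,p_\eps$. For $z=\sqrt\eps Z^+$, a site is $2\eps^2$-fertile with probability at most $e^{-(\bar V-o(1))/\eps}$, uniformly in the site.
\end{Proposition}

\begin{proof}
{\bf Step 1.} We prove the upper bound, for both fields. Fix $0<v<\bar V$. By Lemma \ref{lem:gauss}-(ii), it suffices to show that $n$ is not $2\eps^2$-fertile if $z=\Lc u+h$ on $Q_n$, with $J(u)\le v$ and $|h|\le\eps^{1/3}$.

In this situation $y_n^{2\eps^2}$ is bounded independently of $\eps$. Hence
$$\tilde y=y_n^{2\eps^2}-h+\eps^{1/3}\ \ge\ y_n^{2\eps^2}$$
is a subsolution of $E(\Lc u,C\eps^{1/3})$. Set $u'=u+C\eps^{1/3}\one_{Q(n,2r^3)}$. Then $J(u')\le v+o(1)<\bar V$. In $Q_n$, the function $y_{u'}$ is a supersolution of the same equation, and $y_{u'}\ge1-K$. So $y_{u'}\ge\tilde y$.

If $n$ were $2\eps^2$-fertile, $y_{u'}$ would have a droplet. Switch off the control at the time of this droplet. The resulting field is regular everywhere and has no defects at large times. By Lemma \ref{lem:spread} and Proposition \ref{pr:basic}-(iv),(v), the trajectory tends to $1$ locally uniformly. After a time shift, this contradicts \eqref{eq:V}.

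{\bf Step 2.} We prove the lower bound. Let $u$ be admissible in \eqref{eq:V}. Every solution $y$ of $E(\Lc u,0)$ on $\R^{1+d}$ satisfies $y\ge y_u$. Indeed, on a half-line of times where $y_u\le\theta$, the function $(y_u-y)_+$ is a bounded subsolution for $\partial_t-\Delta+a/2$, so it vanishes. For later times use comparison.

Choose $t_1$ such that $y_u(t_1,\cdot)>1-\theta$ on $\Bb(0,\rho)$ and $|\Lc u|\le\delta/2$ for $t\ge t_1-L$. Suppose that $\sup_{Q_0}|z-\Lc u|\le\eps^{1/3}$. By Proposition \ref{pr:basic}-(iv) and the previous remark, for small $\eps$ the function $y_0^0$ has a seed at $(t_1,0)$. This seed grows into a droplet within $Q_0$. Lemma \ref{lem:gauss}-(iii) now gives $p_\eps\ge\frac12e^{-J(u)/\eps}$.

{\bf Step 3.} In $Q_0$ the equation $E(z,2\eps^2)$ coincides with $E(z+\Lc u,0)$, where $u=\sqrt2\,\eps^2\one_{Q(0,2r^3)}$. The bound on $p_\eps(2\eps^2)$ follows from Lemma \ref{lem:gauss}-(iv) and Step 2.
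\end{proof}

\section{Nucleation and growth in the whole space}\label{sec:whole}

\begin{proof}[Proof of Theorem \ref{th:KJMA}]
We write $\ell=\ell_\eps$.

{\bf Step 1.} We describe the fertile sites for $z=\sqrt\eps Z$. By Proposition \ref{pr:basic}-(i), $y_n^\sigma$ depends only on the restriction of $B\dot W$ to $Q_n$. So families of sites at distance at least $3r^3$ from each other are independent.

Divide $\R^{1+d}$ into \emph{blocks}, the translates of $[0,T[^{1+d}$ by $T\Z^{1+d}$. A block contains $c(T/r^3)^{d+1}$ independent sites, and $T^{d+1}p_\eps\to0$. Therefore
\begin{equation}\label{eq:Lp}
c\,r^{-3(d+1)}p_\eps\le\Lambda_\eps\le p_\eps .
\end{equation}
Together with Proposition \ref{pr:prob}, this proves (i).

Call a site \emph{inner} if it is at distance at least $3r^3$ from the faces of its block. Call a block \emph{occupied} if it has a $0$-fertile inner site. Call it \emph{exceptional} if it has a $2\eps^2$-fertile site which is not inner or not $0$-fertile. By Proposition \ref{pr:prob} and \eqref{eq:Lp}, a block is exceptional with probability at most
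\begin{equation}\label{eq:exc}
C\big(r^3T^d+\sqrt\eps\,T^{d+1}\big)p_\eps=o(T^{d+1}\Lambda_\eps).
\end{equation}
Hence the blocks are occupied independently, each with probability $(1+o(1))(T/\ell)^{d+1}$. The centres of the occupied blocks, divided by $\ell$, converge to a Poisson process of unit intensity.

{\bf Step 2.} From now on $z=\sqrt\eps Z^+$. Fix $\eta$, points $P_1,\dots,P_j$ with positive times, and a large constant $C_2$. With probability tending to one, the following hold in $Q(0,C_2\ell)$.
\begin{itemize}
\item[(a)] The field $z$ is regular everywhere. This follows from Lemma \ref{lem:gauss}-(ii), since $\ell^{d+1}e^{-(\bar V+1)/\eps}\to0$.
\item[(b)] No site with time in $[-T,T]$ is $2\eps^2$-fertile. This follows from Proposition \ref{pr:prob}, since $T\ell^d=\exp\big((\frac d{d+1}\bar V+o(1))/\eps\big)$.
\item[(c)] No block in $\{t\ge T\}$ is exceptional. There the auxiliary problems for $Z^+$ and $Z$ coincide, so \eqref{eq:exc} applies.
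\item[(d)] $|z|\le\eps^{1/3}$ on the cubes $Q(\ell P_i,3R)$.
\end{itemize}
We work on this event.

{\bf Step 3.} Since $Y_\eps\ge-K$, we have $Y_\eps\ge y_n^0$ in $Q_n$. So $Y_\eps$ has a droplet in every occupied block, and Lemma \ref{lem:spread} applies to it.

Conversely, let $P=(t,x)\in Q(\ell P_i,2R)$ satisfy $Y_\eps(P)\ge2\theta$. Starting from $P$, we construct a chain of clear points at which $Y_\eps\ge2\theta$. If the current point is at distance at least $2R$ from the defects, we take the next one from Lemma \ref{lem:front}-(iii). Otherwise we take it from Lemma \ref{lem:key}, and call the step \emph{long}. We stop when a $2\eps^2$-fertile site is within distance $1$. This must happen, because $Y_\eps=0$ for $t\le0$.

All steps have bounded speed. So the chain stays in $Q(0,C_2\ell)$ if $C_2$ is large, and during a time $cT$ it stays in a cube $Q(P'',T/2)$. A long step lasts at least $R$, so each unit cube of defects causes at most six of them. Thus there are at most $6M$ long steps in any time interval of length $cT$, and each covers a distance at most $CR$. As $R/T\to0$, the final site $(t_n,x_n)$ satisfies
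$$|x-x_n|\le(c_*+2\eta)(t-t_n)+CR .$$
By (b) and (c), this site lies in an occupied block.

{\bf Step 4.} For $P_i=(t_i,x_i)$ let $\mathcal B_i=\{(s,x'):s>0,\ |x_i-x'|<c_*(t_i-s)\}$. By Step 1, with probability at least $1-C\eta-o(1)$ no rescaled occupied block lies within distance $C'\eta$ of any $\partial\mathcal B_i$. Here $C,C'$ depend only on $a$, $d$ and the points $P_i$. If $C'$ is large enough, Step 3 leaves two possibilities for each $i$:
\begin{itemize}
\item $\mathcal B_i$ contains a rescaled occupied block, and $Y_\eps$ has a droplet at every point of $Q(\ell P_i,2R)$;
\item $\mathcal B_i$ contains none, and $Y_\eps<2\theta$ on $Q(\ell P_i,2R)$.
\end{itemize}
By (d) and Proposition \ref{pr:basic}-(iv),(v), $Y_\eps(\ell P_i)=1+o(1)$ in the first case and $Y_\eps(\ell P_i)=o(1)$ in the second. Letting $\eps\to0$ and then $\eta\to0$, we get (ii).

For (iii) take $P_1=(t,0)$. The volume of $\mathcal B_1$ is $v_dc_*^dt^{d+1}/(d+1)$. In the first case $\tau_\eps\le\ell t$. In the second case $\tau_\eps>\ell t$, since otherwise Lemma \ref{lem:spread} would give a droplet at $(\ell t+R,0)$.
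\end{proof}

\section{The reversible case}

In this section $d=1$ and $B=\sqrt2\,I$. Set
$$U(y)=-\int_0^yf,\qquad\Ec(y)=\int\Big(\frac12(y')^2+U(y)\Big)dx,\qquad b=\max q .$$
Then $U\ge0$ on $]-\infty,b]$, with zeros only at $0$ and $b$. Moreover $\Ec(q)=\Ec_*=2\int_0^b\sqrt{2U}$. We begin with a nonlinear form of the completion of squares used in the comparison lemma of \cite[Section 3.1]{AG}.

\begin{Lemma}\label{lem:HJ}
We have $\bar V\ge\Ec_*$.
\end{Lemma}

\begin{proof}
Let $u$ be admissible in \eqref{eq:V}. The construction of $y=y_u$ can be carried out in $H^1(\R)$, and $y(t)\to0$ in $H^1(\R)$ as $t\to-\infty$. With $F=y''+f(y)$,
$$\frac d{dt}\Ec(y)=-\langle F,F+\sqrt2u\rangle=\frac12\|u\|_2^2-\Big\|F+\frac u{\sqrt2}\Big\|_2^2 .$$
So $\Ec(y(t))\le J(u)$ for all $t$. At the first time when $\max y=b$, we have $\Ec(y)\ge\int\sqrt{2U(y)}\,|y'|\ge\Ec_*$.
\end{proof}

We compute $\Lambda_\eps$ on the circle $\T=\R/T\Z$. Let $H_0=-\partial_x^2+a$, and let $\mu$ be the centred Gaussian measure on $C(\T)$ with covariance $\eps H_0^{-1}$. Set
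$$\nu(dy)=\exp\Big(-\frac1\eps\int_\T U_1(y)\Big)\mu(dy),\qquad U_1(y)=U(y)-\frac a2y^2 .$$
The equation on $\T$ is reversible with respect to the finite measure $\nu$ (see \cite{DZ}). Let $\Pb_\nu$ be the law of its solution $Y$ with initial measure $\nu$. Let $D_\eps$ be $T$ times the right hand side of \eqref{eq:Langer}. The next result is proved in Appendix \ref{app:circle}.

\begin{Proposition}\label{pr:circle}
There is a Borel set $\Gc\subset C(\T)$ such that:
\begin{itemize}
\item[(i)] $\nu(\Gc)\to1$, and every $y\in\Gc$ has spatial mean less than $1/2$;
\item[(ii)] $\nu(\{\|y\|_\infty\le2\theta\}\setminus\Gc)=o(D_\eps)$;
\item[(iii)] $\Psi(t):=\Pb_\nu(Y(0)\in\Gc,\ Y(t)\notin\Gc)\sim tD_\eps$, uniformly for $R\le t\le3T^2$.
\end{itemize}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{th:Langer}]
Inequality \eqref{eq:amalgam} and Lemma \ref{lem:gauss} hold on the circle, with the energy computed over one period. Lemmas \ref{lem:threshold}, \ref{lem:spread} and \ref{lem:key} then apply to periodic solutions, with $3M$ in place of $M$. By Proposition \ref{pr:basic}-(i), the estimates of Section \ref{sec:whole} for occupied and exceptional blocks hold for the blocks $[jT,(j+1)T[\,\times\T$.

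Put $t=T^2$, and let $\Pb'$ be the restriction of $\Pb_\nu$ to $\{Y(0)\in\Gc\}$. The noise is independent of $Y(0)$. It is regular on $[0,3t]\times\T$ outside an event of probability at most $CT^3e^{-(\bar V+1)/\eps}$. By Lemma \ref{lem:HJ} this is $o(D_\eps)$, and we discard this event.

Let $\Gamma_\sigma$ be the event that the solution with initial datum $Y(0)$ and forcing $\sigma$ has a droplet at some time in $[R,t+T]$. On $\Gamma_0$, Lemma \ref{lem:spread} gives $Y\ge1-\theta$ at all clear points at time $t+CT$. The other points of the circle have measure $O(R)$, so $Y(t+CT)\notin\Gc$. Using also Lemma \ref{lem:gauss}-(iv), conditionally on $Y(0)$, we obtain
\begin{equation}\label{eq:Gamma}
\Pb'(\Gamma_0)\le\Pb'(\Gamma_{\eps^2})\le(1+o(1))\,tD_\eps .
\end{equation}
Each of the $T$ blocks in $[0,t[\,\times\T$ is occupied, independently, with probability $(1+o(1))T^2\Lambda_\eps$. An occupied block implies $\Gamma_0$. So \eqref{eq:Gamma} gives $T\Lambda_\eps\le(1+o(1))D_\eps$.

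For the converse, let $\Gamma'$ be the event that some site with time in $[t-T,2t+T[$ is $2\eps^2$-fertile. By \eqref{eq:exc}, $\Pb'(\Gamma')\le(1+o(1))\,tT\Lambda_\eps$.

Suppose that neither $\Gamma_{\eps^2}$ nor $\Gamma'$ occurs. By Lemma \ref{lem:threshold}, $Y<\theta$ at all clear points with time in $[t/2,t]$. By repeated use of Lemma \ref{lem:key}, $Y<2\theta$ at all clear points with time in $[t,2t+T/2]$. For some $s$ in a fixed set $\{R,2R,\dots,CR\}$, the whole circle is clear at time $2t+s$. By Lemma \ref{lem:front}-(i) we then have $\|Y(2t+s)\|_\infty\le2\theta$. By stationarity and Proposition \ref{pr:circle}-(ii), $Y(2t+s)\in\Gc$ outside an event of measure $o(D_\eps)$.

By reversibility, $\Pb_\nu(Y(2t)\notin\Gc,\,Y(2t+s)\in\Gc)=\Psi(s)=O(RD_\eps)$. Therefore
$$(2+o(1))\,tD_\eps=\Psi(2t)\le\Pb'(\Gamma_{\eps^2})+\Pb'(\Gamma')+O(RD_\eps)\le(1+o(1))\,t\,(D_\eps+T\Lambda_\eps).$$
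Hence $T\Lambda_\eps\sim D_\eps$, which is \eqref{eq:Langer}. Theorem \ref{th:KJMA}-(i) now gives $\bar V=\Ec_*$.
\end{proof}

\section*{Appendix}
\appendix

\section{Fronts}\label{app:fronts}

\begin{proof}[Proof of Lemma \ref{lem:front}]
By Proposition \ref{pr:basic}-(iv),(v), it suffices to find $\rho,\tau$ which work for free solutions with values in $[0,1]$, with a strict inequality in the conclusion of (ii). Part (i) is then trivial.

We use radial versions of the barriers of Fife and McLeod \cite{FM}. The function $\phi(s)=(1+e^{-s/\sqrt2})^{-1}$ satisfies $\phi''+f(\phi)=c_*\phi'$, and $\phi''(s)$ has the sign of $-s$. Take a smooth $\chi$ on $\R^d$ with $|\nabla\chi|\le1$, $\Delta\chi\le\eta/2$, and $\chi(x)=|x|$ outside a ball $\Bb(0,\rho_1)$. With $\vartheta(t)=2\theta e^{-at/2}$, set
$$w^\pm=\phi(S^\pm)\pm\vartheta,\qquad S^\pm=(c_*\pm\eta/2)\,t\pm\big(\chi(x)-\varrho+C_3(2\theta-\vartheta)\big).$$
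A computation shows that $\pm\big(\partial_tw^\pm-\Delta w^\pm-f(w^\pm)\big)$ equals
$$\phi'\Big(\frac\eta2-\Delta\chi\Big)\pm\phi''\,(1-|\nabla\chi|^2)+\Big[\frac a2(C_3\phi'-1)\vartheta\pm\big(f(\phi)-f(\phi\pm\vartheta)\big)\Big].$$
Where $\phi$ is within $\theta$ of $0$ or $1$, the bracket is nonnegative by \eqref{eq:theta}. Elsewhere $\phi'\ge c$, and it is nonnegative for large $C_3$. So $w^+$ is a supersolution and $w^-$ a subsolution, as long as $\pm S^\pm\le0$ on $\Bb(0,\rho_1)$.

For (ii), fix $\varrho$ so large that the condition on $S^-$ holds for all $t\ge0$. Take $\rho$ such that $w^-(0,\cdot)\le-\theta$ outside $\Bb(0,\rho)$. As $w^-(0,\cdot)\le1-2\theta$, a solution with a seed at the origin lies above $w^-$. If $\tau$ is large, $w^-(s,x)>1-\theta$ for $s\ge\tau$ and $|x|\le(c_*-\eta)s+\rho$.

For (iii), take $\varrho=(c_*+3\eta/4)\tau$ with $\tau$ large. The condition on $S^+$ holds up to time $\tau$. Moreover $w^+(0,\cdot)\ge2\theta$ everywhere, $w^+(0,x)\ge1$ for $|x|\ge(c_*+\eta)\tau$, and $w^+(\tau,0)<2\theta$. So a solution which is at most $2\theta$ on $\Bb(0,(c_*+\eta)\tau)$ at time $0$ is less than $2\theta$ at $(\tau,0)$.
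\end{proof}

To see that $\bar V<\infty$, let $u$ be the indicator function of $[-1,0]\times\Bb(0,\varrho')$. As $\varrho'\to\infty$, the functions $y_u$ stay bounded and converge locally to a function of time only, which exceeds $1$ for $t\ge0$. At a fixed large time we thus have $y_u\ge-\theta$ everywhere and, for large $\varrho'$, a seed at $x=0$. Comparison with $w^-$ and with $y'=f(y)$ gives $y_u\to1$.

\section{The Gibbs measure on a long circle}\label{app:circle}

We prove Proposition \ref{pr:circle}. The test function is of the type used in \cite{BEGK,HKN}. Since we only need times of order a power of $\log(1/\eps)$, no spectral gap estimate is required.

Let $e>0$ be the normalized eigenfunction of $H$ for $-\lambda$; it is even. The essential spectrum of $H$ is $[a,\infty[$, so
\begin{equation}\label{eq:Htilde}
\tilde H:=H+2\lambda\,e\otimes e+\|q'\|_2^{-2}\,q'\otimes q'\ \ge\ cH_0 .
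\end{equation}
Let $\Pi$ be the projection of $L^2(\T)$ on the frequencies at most $\eps^{-1/2}$. On $\T$ we replace $q$ and $e$ by the projections of their periodizations, keeping the same letters. The equations which they satisfy then hold up to errors $O(\eps^\infty)$, that is, smaller than any power of $\eps$. By a partition of unity, \eqref{eq:Htilde} remains true on $\T$. Let $\mathcal M$ be the set of translates of $q$.

\medskip\noindent{\bf Step 1. The energy landscape.} Set
$$\Sc=\{y\in H^1(\T):\ \max y\le b,\ \|y\|_2^2\le\sqrt T\}.$$
For $y\in\Sc$ the energy density is nonnegative and $\min|y|\le T^{-1/4}$. Therefore
\begin{equation}\label{eq:MM}
\Ec(y)\ge2\Big|\int_0^{y(x)}\sqrt{2U}\Big|-o(1)\qquad\text{for all }x\in\T.
\end{equation}
For each $b'<b$ we have $U(s)\ge c(b')s^2$ on $]-\infty,b']$. So points of $\partial\Sc$ with bounded energy satisfy $\max y=b-o(1)$. Hence $\Ec\ge\Ec_*-o(1)$ on $\partial\Sc$.

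Let $S$ be the time one map of the free equation, and set $\Oc=S^{-1}\Sc$. Along free trajectories,
\begin{equation}\label{eq:diss}
\Ec(y)-\Ec(Sy)=\int_0^1\|\partial_ty\|_2^2\,dt\ge\|y-Sy\|_2^2 .
\end{equation}
We claim the following, along any sequence $\eps\to0$.
\begin{itemize}
\item[(a)] If $y_\eps\in\partial\Oc$ and $\Ec(y_\eps)\le\Ec_*+o(1)$, then $\mathrm{dist}_{H^1}(y_\eps,\mathcal M)\to0$.
\item[(b)] If $y_\eps\in\Oc$ and $\Ec(y_\eps)\le o(1)$, then $\|y_\eps\|_{H^1}\to0$.
\end{itemize}
In case (a), $Sy_\eps\in\partial\Sc$, so the quantities in \eqref{eq:diss} tend to zero. Translate a maximum point of $Sy_\eps$ to the origin. Any local limit of the trajectories on $]0,1]\times\R$ is stationary and has its maximum $b$ at $0$, so it equals $q$.

This limit uses up all the energy. So the energy of $Sy_\eps$ outside a large interval is small. Arguing as in \eqref{eq:MM}, $Sy_\eps$ is uniformly small there, hence small in $H^1$. By \eqref{eq:diss}, $w=y_\eps-q\to0$ in $L^2$. Since $U''\ge-1$,
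$$\Ec(y_\eps)\ge\Ec_*+\tfrac12\|w'\|_2^2-\tfrac12\|w\|_2^2-o(1),$$
and (a) follows. In case (b), \eqref{eq:MM} gives $Sy_\eps\to0$ uniformly, hence in $H^1$, and we conclude in the same way.

\medskip\noindent{\bf Step 2. The test function.} Fix small constants $\xi_0\ll\rho_0\le\theta$. Let $\Tc$ be the set of functions
$$y=(q+w)(\cdot-x),\qquad w=\xi e+w^\perp,\quad w^\perp\perp e,q',\quad|\xi|<\xi_0,\quad\|w^\perp\|_{H^1}<\rho_0,\quad x\in\T .$$
By the implicit function theorem these are smooth coordinates, uniformly in $\eps$. By \eqref{eq:Htilde} and Taylor's formula, $\Ec$ is convex in $w^\perp$ on $\overline\Tc$, and
$$\Ec(y)\ge\Ec_*-C\xi^2+c\|w^\perp\|_{H^1}^2-o(1),\qquad\Ec(q+\xi e)\le\Ec_*-\frac\lambda4\xi^2+o(1).$$
By this and (a), we can fix $\kappa>0$ so that $\{\Ec\le\Ec_*+\kappa\}$ has two properties. It avoids the part $\|w^\perp\|_{H^1}=\rho_0$ of $\partial\Tc$, and it meets $\partial\Oc$ only in $\Tc\cap\{|\xi|<\xi_0/2\}$.

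Fix $x$ and $\xi$ with $\xi_0/2\le|\xi|\le\xi_0$. The corresponding slice of $\{\Ec\le\Ec_*+\kappa\}$ is convex, contains $w^\perp=0$ and avoids $\partial\Oc$. The trajectory of $q+\xi e$ has too little energy to meet $\partial\Sc$, and $q+\xi e\in\Sc$ exactly when $\xi<0$. Hence $\one_\Oc=\one_{\xi<0}$ on the slice.

Let $0\le\chi_0\le1$ be smooth, equal to $1$ near $0$ and supported in $[-\xi_0/2,\xi_0/2]$. Set
$$\Theta(\xi)=c_\eps\int_\xi^\infty\chi_0(s)e^{-\lambda s^2/2\eps}\,ds,$$
where $c_\eps\sim\sqrt{\lambda/2\pi\eps}$ is chosen so that $\Theta(-\infty)=1$. Let $g_0=\Theta(\xi)$ on $\Tc$ and $g_0=\one_\Oc$ elsewhere. By the above, $g_0$ is smooth on $\{\Ec<\Ec_*+\kappa\}$. Let $0\le\chi_1\le1$ be smooth, equal to $1$ below $\Ec_*+\kappa/3$ and to $0$ above $\Ec_*+\kappa/2$. Define
$$g(y)=g_0(\Pi y)\,\chi_1(\Ec(\Pi y)),\qquad\Gc=\{g>1/2\}.$$
This is a smooth, compactly supported function of finitely many Fourier modes. By It\^o's formula it belongs to the domain of the generator $\mathcal K$ in $L^2(\nu)$, and
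$$\mathcal Kg=\eps\operatorname{Tr}D^2g+\langle(\Pi y)''+f(y),\nabla g\rangle,\qquad|\mathcal Kg|+\|\nabla g\|_2\le\eps^{-C}(1+\|y\|_\infty^3).$$

\medskip\noindent{\bf Step 3. Rough bounds.} As $U_1\ge-C$, we have $\nu\le e^{CT/\eps}\mu$. Under $\mu$, the pointwise variances of $y$ and $y-\Pi y$ are at most $C\eps$ and $C\eps^{3/2}$. Gaussian concentration gives
$$\mu(\|y\|_\infty>s)\le e^{-cs^2/\eps}\quad(s\ge T),\qquad\mu(\|y-\Pi y\|_\infty>\eps^{1/8})\le e^{-c\eps^{-5/4}} .$$
So in all the integrals below we may assume $\|y\|_\infty\le T$ and $\|y-\Pi y\|_\infty\le\eps^{1/8}$. The error is smaller than $e^{-C/\eps}$ for every $C$.

Let $\nu'$ be the restriction of $\nu$ to this set. There $\int U_1(y)=\int U_1(\Pi y)+o(1)$, and
$$-\int U_1(\Pi y)\le(1-\eps)\Big[\frac12\langle H_0\Pi y,\Pi y\rangle-\Ec(\Pi y)\Big]+C\eps T.$$
The rank $n$ of $\Pi$ is at most $CT\eps^{-1/2}$. The $\mu$-integral of $\exp\big(\frac{1-\eps}{2\eps}\langle H_0\Pi y,\Pi y\rangle\big)$ is $\eps^{-n/2}=e^{o(1/\eps)}$. Hence, for each fixed $v$,
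\begin{equation}\label{eq:rough}
\nu'(\Ec(\Pi y)\ge v)\le e^{-(v-o(1))/\eps}.
\end{equation}
In particular, the region where $\chi_1\neq1$ contributes $O(\eps^\infty)D_\eps$ to every integral below.

Suppose that $\|y\|_\infty\le2\theta$ and $\Ec(\Pi y)\le\Ec_*+\kappa/3$. Then $\Pi y\notin\Tc$, $\|S\Pi y\|_\infty\le3\theta$ and $\|S\Pi y\|_2\le C$. So $g(y)=1$, and (ii) is proved.

On $\Gc$ we have $\|\Pi y\|_2\le T^{1/4}+C$ by \eqref{eq:diss}, which gives the bound on the mean in (i). By (b) and \eqref{eq:rough}, $\nu(\Gc\cap\{\|y\|_\infty>\rho_0\})\to0$. In view of (ii), it remains to show that $\nu(\|y\|_\infty\le\rho_0)\to1$.

We use the following observation. Let $w$ be centred Gaussian with covariance at most $C\eps H_0^{-1}$. Let $|\mathcal R(w)|\le C\|w\|_\infty\|w\|_2^2/\eps$ for $\|w\|_\infty\le C\rho_0$. Then $\mathcal R=o(1)$ uniformly on $\{\|w\|_\infty\le\eps^{2/5}\}$. The complement of this set has probability at most $e^{-c\eps^{-1/5}}$. If $\rho_0$ is small, the Cauchy-Schwarz inequality gives
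\begin{equation}\label{eq:tail}
\Eb\big[e^{\mathcal R};\ \eps^{2/5}<\|w\|_\infty\le C\rho_0\big]\le e^{CT}e^{-c\eps^{-1/5}}=O(\eps^\infty).
\end{equation}
Taking $\mathcal R=-\eps^{-1}\int U_1$ completes the proof of (i).

\medskip\noindent{\bf Step 4. The integral near the critical droplets.} If $\Pi y\in\Tc$, write $y=(q+w)(\cdot-x)$, with $x$ and $\xi$ the coordinates of $\Pi y$. Let $m$ be the measure $\one_{\{\Pi y\in\Tc\}}\,e^{-\lambda\xi^2/\eps}\nu'$.

By translation invariance, the change of variables $y\mapsto(x,w)$ gives a factor $T$ and an integral over the hyperplane $\langle w,q'\rangle=0$. This integral carries the weight $\delta(\langle w,q'\rangle)\,(\|q'\|_2^2-\langle w,q''\rangle)$. By the Cameron-Martin formula, on the hyperplane the density of $m$ with respect to $\mu(dw)$ is
$$(1+o(1))\exp\Big(-\frac{\Ec_*}\eps-\frac1{2\eps}\langle(\tilde H-H_0)w,w\rangle+\mathcal R(w)\Big),$$
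with $\mathcal R$ as in Step 3.

The quadratic term turns $\mu$ into $\det(\tilde HH_0^{-1})^{-1/2}$ times the Gaussian measure with covariance $\eps\tilde H^{-1}$. Under this measure, the density of $\langle w,q'\rangle$ at $0$ is asymptotic to $(2\pi\eps\Ec_*)^{-1/2}$. After conditioning on $\langle w,q'\rangle=0$, the covariance is at most $C\eps H_0^{-1}$. In particular $\Eb\|\Pi w\|_{H^1}^2\le C\eps n\to0$, so the restrictions which define $m$ hold with probability tending to one. By the observation of Step 3, the total mass of $m$ satisfies
\begin{equation}\label{eq:mass}
|m|\sim T\sqrt{\frac{\Ec_*}{2\pi\eps}}\ \det(\tilde HH_0^{-1})^{-1/2}\,e^{-\Ec_*/\eps},
\end{equation}
and $\{\|w\|_\infty>\eps^{2/5}\}$ has mass $O(\eps^\infty)|m|$.

Identify $\T$ with $[-T/2,T/2]$. The kernel of $(\tilde H-H_0)H_0^{-1}$ is bounded by $Ce^{-c|x|}+O(\eps^\infty)$ and converges pointwise to its analogue on $\R$. By Fredholm's series and Hadamard's inequality, the determinant converges to the one on $\R$.

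On $\R$ let $F(\zeta)=\det\big((H+\zeta)(H_0+\zeta)^{-1}\big)$. Replacing $H$ by $\tilde H$ multiplies $F$ by $\frac{(\zeta+\lambda)(\zeta+1)}{(\zeta-\lambda)\zeta}$. So our determinant is $-F'(0)$. The Jost-Pais formula (see \cite[Chapter 5]{Simon}) states that
$$F(\zeta)=\frac{\psi_-'\psi_+-\psi_-\psi_+'}{2\sqrt{a+\zeta}},$$
where $(H+\zeta)\psi_\pm=0$ and $\psi_\pm\sim e^{\mp x\sqrt{a+\zeta}}$ as $x\to\pm\infty$. At a zero of the Wronskian, its derivative in $\zeta$ is $\int\psi_-\psi_+$. We have $q\sim\alpha e^{-\sqrt a|x|}$ with $\alpha=6a/\beta$, so $\psi_\pm=\mp q'/(\alpha\sqrt a)$ at $\zeta=0$. Thus
\begin{equation}\label{eq:det}
\det(\tilde HH_0^{-1})\to\frac{\Ec_*}{2a^{3/2}\alpha^2},\qquad\text{and so}\qquad\frac\lambda{2\pi}\,|m|\sim D_\eps .
\end{equation}

\medskip\noindent{\bf Step 5. Conclusion.} We compute at $x=0$, for $\|w\|_\infty\le\eps^{2/5}$. Differentiating the coordinates gives $\operatorname{Tr}D^2\xi=O(1)$ and, up to $O(\eps^\infty)$, $\nabla\xi=e+O(\|w\|_\infty)\,q'$. Moreover
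$$y''+f(y)=-Hw+O(\|w\|_\infty^2)+O(\eps^\infty),\qquad\eps\Theta''=-\lambda\xi\Theta'.$$
Using $He=-\lambda e$ and $Hq'=0$, we see that the terms linear in $\xi$ cancel in $\mathcal Kg$. Hence
$$\mathcal Kg=O(\eps^{4/5})\,\Theta'(\xi),\qquad\eps\|\nabla g\|_2^2=(1+o(1))\frac\lambda{2\pi}e^{-\lambda\xi^2/\eps}.$$
In the rest of the tube, where $\chi_1=1$, both $(\mathcal Kg)^2$ and $\|\nabla g\|_2^2$ are at most $\eps^{-C}e^{-\lambda\xi^2/\eps}$. Also $\min(\Theta,1-\Theta)^2\le Ce^{-\lambda\xi^2/\eps}$. So Steps 3 and 4 give, with norms in $L^2(\nu)$,
$$\langle g,-\mathcal Kg\rangle=\eps\int\|\nabla g\|_2^2\,d\nu\sim D_\eps,\qquad\|\mathcal Kg\|^2\le C\eps^{3/5}D_\eps,\qquad\|g-\one_\Gc\|^2\le CD_\eps .$$
The operator $\mathcal K$ is selfadjoint and nonpositive, and $s-s^2/2\le1-e^{-s}\le s$ for $s\ge0$. By the spectral theorem, uniformly for $t\le3T^2$,
$$\tfrac12\,\Eb_\nu\big[(g(Y(t))-g(Y(0)))^2\big]=\langle g,(I-e^{t\mathcal K})g\rangle=(1+o(1))\,tD_\eps .$$
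Replacing $g$ by $\one_\Gc$ changes the square root of the left hand side by $O(\sqrt{D_\eps})$, which is negligible for $t\ge R$. After this replacement the left hand side equals $\Psi(t)$, by reversibility. This proves (iii).\qed

\end{document}
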